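\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathscr E}
\newcommand{\e}{\varepsilon}
\newcommand{\ab}{\bar a}
\newcommand{\Lb}{\bar\Delta}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\err}{\mathsf{err}}

\begin{document}
\title{Weak error of arbitrary order for the Dean--Kawasaki approximation of non-gradient interacting diffusions}
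\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study diffusing particles on the torus in Poisson equilibrium, with mean number $N$, whose mobility depends at order one on their nearest neighbours. The system is of non-gradient type, and its coarse-grained density satisfies no closed equation. For every $K$, we prove that a regularized Dean--Kawasaki equation with the homogenized diffusion matrix, completed by finitely many local counterterms with vanishing coefficients, reproduces all space-time moments of the fluctuation field up to $O(N^{-K})$. We also prove that the $m$-th cumulant of the empirical measure equals $N^{1-m}$ times the Dean--Kawasaki prediction, up to a polynomially smaller error. Both results hold in every dimension and need no smallness or regularity of the interaction.
\end{abstract}

\section{Introduction}

For $N$ diffusing particles whose equilibrium is an ideal gas, fluctuating hydrodynamics predicts that the density solves
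\begin{equation}\label{eq:DK}
\partial_t\rho=\nabla\cdot(\ab(\rho)\nabla\rho)-N^{-1/2}\,\nabla\cdot\big(\sqrt{2\rho\,\ab(\rho)}\,\xi\big).
\end{equation}
Here $\xi$ is an $\R^d$-valued space-time white noise and $\ab(\rho)$ is the bulk diffusion matrix. For constant $\ab$ this is the Dean--Kawasaki (DK) equation of independent Brownian motions \cite{Dean,Kaw}. Djurdjevac, Kremp and Perkowski \cite{DKP} asked how well a regularized, well-posed version of it approximates the law of the particles, and they proved a weak error bound.

Their argument, like the later results of high order, uses that the DK equation is \emph{exact} for independent and for mean-field particles: it is the martingale problem of the empirical measure. Most applications of fluctuating hydrodynamics are of a different kind. Each particle interacts strongly with a few neighbours, the matrix $\ab$ arises by homogenization, and \eqref{eq:DK} is only an effective equation. It is expected to give the leading order of every cumulant, and to become accurate to any order once finitely many local terms are added.

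We prove both statements for the non-gradient diffusions of Giunti, Gu and Mourrat \cite{GGM} in equilibrium. Let $\mu^N$ be the empirical measure. Given $K$, we construct a version of \eqref{eq:DK}, mollified at an almost macroscopic scale, whose solution $\rho^N$ satisfies
\[
\Big|\E\prod_{i=1}^m\sqrt N\langle\mu^N-1,\varphi_i\rangle-\E\prod_{i=1}^m\sqrt N\langle\rho^N-1,\varphi_i\rangle\Big|\lesssim N^{-K}
\]
for every $m$ and all smooth space-time test functions. The counterterms do not depend on $m$ or on the test functions, and their number does not depend on $N$.

Since there is no duality, we isolate three properties shared by the particles and the SPDE. They imply that a local observable can be replaced, to any accuracy, by a local polynomial in the density. We deduce that if two such fields agree up to an error $\eta$ at one scale, then at a slightly larger scale their difference is a single local term plus a much smaller error. Conservation of mass puts this term in divergence form, so a counterterm cancels it, and the procedure can be repeated.

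Section~\ref{sec:pre} contains the setting and the results. Section~\ref{sec:well} treats well-posedness and verifies the three properties. Section~\ref{sec:comp} compares two fields that have them, and Section~\ref{sec:weak} carries out the iteration.

\paragraph{Related work on Dean--Kawasaki equations and non-gradient systems}
The only martingale solutions of the DK equation with constant $\ab$ are empirical measures \cite{KLR}, so some regularization is needed. For independent particles, weak errors of arbitrary order were obtained by Cornalba and Fischer \cite{CF} for discretizations, and by Damnjanovi\'c, Djurdjevac and Perkowski \cite{DDP} for a spectral regularization. Mean-field interactions are treated in \cite{CFIR}, to arbitrary order, and in \cite{DJP}. For the zero-range and symmetric exclusion processes, conservative SPDEs reproduce the large deviations, and for the latter also the Gaussian fluctuations \cite{FG,DFG}. Gess and Konarovskyi \cite{GK} study higher-order Gaussian approximations of symmetric exclusion.

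For non-gradient systems the equilibrium central limit theorem is classical, see \cite{Fun}. For our model, Gu, Mourrat and Nitzschner \cite{GMN} proved an algebraic rate for the two-point function. Relaxation and quadratic fluctuations of non-gradient exclusion are studied in \cite{GY,GZ}. We know of no earlier approximation of arbitrary order for a non-gradient system. The picture that we confirm comes from physics: the leading cumulants are those of macroscopic fluctuation theory \cite{BDGJL}, and local corrections of all orders are postulated in the effective field theory of diffusion \cite{CDH,JK}.

We rely on the homogenization rate of \cite{GGM}, the smoothness of $\ab$ from \cite{GGMN}, and an algebraic lemma of \cite{CH}. Lemma~\ref{lem:loc} is a variant of the localization estimates in \cite{JLQY,Gu}, and Lemma~\ref{lem:hom} is a two-scale expansion in the spirit of \cite{GMN,GY}. Lemma~\ref{lem:BG} can be read as a Boltzmann--Gibbs principle \cite{BR} of arbitrary order. Its proof borrows from Avellaneda and Lin \cite{AL} the idea of subtracting a polynomial at each of a sequence of scales.

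\section{Preliminaries and main results}\label{sec:pre}

\begin{assumption}\label{ass}
The function $a$ maps point configurations in $\R^d$ measurably to symmetric matrices with $\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}$, and it depends only on the points in a ball $B_{r_0}$. Moreover $a(R\mu)=Ra(\mu)R$ for every reflection $R$ of a coordinate.
\end{assumption}

Let $\e=N^{-1/d}$. Place a Poisson$(N)$ number of particles independently and uniformly on $\T^d=\R^d/\mathbb Z^d$, and let them evolve with generator
\[
\sum_i\nabla_{x_i}\cdot a\Big(\sum_{j\ne i}\delta_{(x_j-x_i)/\e}\Big)\nabla_{x_i}.
\]
The process is stationary and reversible. We index it by $t\in\R$ and put $\mu^N_t=N^{-1}\sum_i\delta_{X^i_t}$. Since $r_0$ is arbitrary, every microscopic density is covered. Let $\ab(\rho)$ be the bulk diffusion matrix at density $\rho$, whose definition is recalled in Section~\ref{sec:particles}. It is diagonal by symmetry and smooth in $\rho$ by the main theorem of \cite{GGMN}. We write $\ab=\ab(1)$, $\Lb=\nabla\cdot\ab\nabla$ and $P_t=e^{t\Lb}$. Space-time multi-indices have parabolic length $|\alpha|=2\alpha_0+\alpha_1+\dots+\alpha_d$.

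If the current in \eqref{eq:DK} is written as $-\ab\nabla\rho+W$, then that equation becomes $W=\sqrt{2\ab/N}\,\xi+\PP^{\rm DK}$ with
\begin{equation}\label{eq:PDK}
\PP^{\rm DK}=W-\big(\ab^{-1}\rho\,\ab(\rho)\big)^{-1/2}\big(W+(\ab(\rho)-\ab)\nabla\rho\big).
\end{equation}
Let $\PP^{\rm DK}_q$ be the Taylor polynomial of degree $q$ of \eqref{eq:PDK} in $(\rho-1,\nabla\rho,W)$. Its monomials are $(\rho-1)^iW$ and $(\rho-1)^i\nabla\rho$ with $i\ge1$.

We regularize at the scale $\lambda=\e^\delta$, where $0<\delta\le1/4$. Take $k\in C_c^\infty((0,1)\times B_1)$ even in each space variable, with integral one and with vanishing moments of orders $1,\dots,k_0$. Put $k_\lambda(t,x)=\lambda^{-d-2}k(t/\lambda^2,x/\lambda)$. For an $\R^d$-valued polynomial $\PP$ in finitely many derivatives, consider
\begin{equation}\label{eq:SPDE}
\partial_t\rho=\Lb\rho-\nabla\cdot W,\qquad
W=k_\lambda*\Big(\sqrt{2\ab/N}\,\xi+\PP\big([\partial^\alpha(\rho-1)],[\partial^\alpha W]\big)\Big).
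\end{equation}
The brackets truncate each argument at $b:=\log^2N$ times its typical size. This size is $N^{-1/2}\lambda^{-d/2-|\alpha|}$ for $\partial^\alpha(\rho-1)$ and $N^{-1/2}\lambda^{-d/2-1-|\alpha|}$ for $\partial^\alpha W$. The first equation is understood as $\rho(t)=M-\int_{-\infty}^tP_{t-r}\nabla\cdot W(r)\,dr$, where $NM$ is Poisson$(N)$ and independent of $\xi$.

\begin{theorem}[Main results]\label{thm:main}
Let $d\ge1$ and let Assumption~\ref{ass} hold. Below, $\varphi_i\in C_c^\infty(\R\times\T^d)$ and $\langle\cdot,\cdot\rangle$ is the space-time pairing.

\emph{(i)} For every $K\in\mathbb N$ and every sufficiently small $\delta>0$ there are $c>0$, a kernel $k$ and polynomials $\RR_N$ with the following properties. They have degree at most $2K+1$, they involve a fixed finite set of derivatives, and their coefficients are $O(N^{-c})$. For large $N$, equation \eqref{eq:SPDE} with $\PP=\PP^{\rm DK}_{2K+2}+\RR_N$ has a unique solution $\rho^N$. It is smooth and stationary and it conserves mass. On a bounded time interval it is positive with probability $1-O(N^{-p})$ for every $p$. For all $m$,
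\begin{equation}\label{eq:main}
\Big|\E\prod_{i=1}^m\sqrt N\langle\mu^N-1,\varphi_i\rangle-\E\prod_{i=1}^m\sqrt N\langle\rho^N-1,\varphi_i\rangle\Big|\lesssim_{m,\varphi}N^{-K}.
\end{equation}

\emph{(ii)} For every $m\ge2$ there is $c_m>0$ such that the joint cumulant of $\langle\mu^N,\varphi_1\rangle,\dots,\langle\mu^N,\varphi_m\rangle$ equals
\[
N^{1-m}\big(\tau_m(\varphi_1,\dots,\varphi_m)+O(N^{-c_m})\big).
\]
Here $\tau_m$ is the leading coefficient in the formal small-noise expansion of the same cumulant for \eqref{eq:DK}, that is, the sum of tree diagrams defined in Section~\ref{sec:diag}.
\end{theorem}

Well-posedness is Proposition~\ref{prop:well}, and the two estimates are proved in Section~\ref{sec:proof}. To illustrate (ii), associate with a test function $\varphi$ the quantities
\begin{equation}\label{eq:fv}
\bar\varphi=\iint\varphi,\qquad f(t)=\int_t^\infty P_{r-t}\Big(\varphi(r)-\int_{\T^d}\varphi(r)\Big)dr,\qquad v(t)=\int_\R P_{|t-r|}\varphi(r)\,dr .
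\end{equation}
Then $\tau_3(\varphi,\varphi,\varphi)=\bar\varphi^{\,3}+6\iint v\,\nabla f\cdot\big((\ab+\ab'(1))\nabla f-\ab'(1)\nabla v\big)$. In particular, a Gaussian field cannot achieve a better rate than $N^{-1/2}$ in \eqref{eq:main}.

The theorem concerns equilibrium and polynomial observables of the time-integrated field. Unlike in \cite{DKP}, positivity holds only with high probability. The counterterms are produced by a finite recursion from moments of the particle system, and we do not compute them in closed form.

\paragraph{Notation}
We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le C_\gamma N^\gamma B$ for every $\gamma>0$. For random variables this is meant in every $L^p$, $p<\infty$. A quantity is \emph{negligible} if it is $\prec N^{-p}$ for all $p$, and $A\approx B$ means that $A-B$ is negligible. Let $C_s=[-s^2,s^2]\times B_s$ and $\nu_m=d(m-2)/2$. The scales $s,\sigma,S$ are constant multiples of fixed powers of $\e$.

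A family of test functions $\varphi=\varphi_N$ is \emph{$s$-regular} if it is supported in $\{|t|\le T_N\}$ with $T_N\prec1$, and
\[
\int_\R\|\partial^\alpha\varphi(t)\|_{L^2}\,dt\prec s^{-|\alpha|}\quad\text{for every }\alpha.
\]
An \emph{$s$-regular polynomial} in a field $u$ is a sum of boundedly many products $u(\varphi_1)\cdots u(\varphi_m)$ of bounded length, with $s$-regular $\varphi_i$ and coefficients $\prec1$. It is \emph{supported} in a set if all the $\varphi_i$ are. A bound valid for all regular families is uniform over families with common regularity bounds, because one can select a worst member for each $N$.

We put $Z=\sqrt N(M-1)$. Its cumulant of order $j\ge2$ is $\e^{\nu_j}$. By Skorokhod embedding there is a standard Gaussian $Z^0$ with $Z-Z^0\prec N^{-1/4}$. The Ornstein--Uhlenbeck field
\[
u^0(t)=Z^0-\int_{-\infty}^tP_{t-r}\nabla\cdot\sqrt{2\ab}\,\xi(r)\,dr
\]
has covariance $P_{|t-t'|}$. Its expectation is denoted by $\E_0$, and all Wick products refer to $\E_0$. We write $\Gamma$ and $d\Gamma$ for second quantization in Fock space. Finally $g=\e^{\theta/2}$, where $\theta\in(0,1/4]$ is the exponent of Proposition~\ref{prop:particles}. It depends only on $d,\Lambda,r_0$.

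\section{Well-posedness and local structure}\label{sec:well}

\subsection{Well-posedness}

Write $\rho=1+N^{-1/2}k_\lambda*u$ and $W=N^{-1/2}k_\lambda*w$. Then \eqref{eq:SPDE} becomes
\begin{equation}\label{eq:u}
u(t)=Z-\int_{-\infty}^tP_{t-r}\nabla\cdot w(r)\,dr,\qquad w=\sqrt{2\ab}\,\xi+h,\qquad h=\tilde\PP([X]).
\end{equation}
The vector $X$ consists of the normalized derivatives $\lambda^{d/2+|\alpha|}\partial^\alpha k_\lambda*u$ and $\lambda^{d/2+1+|\alpha|}\partial^\alpha k_\lambda*w$. The bracket truncates at $\pm b$, and $\tilde\PP$ is $\sqrt N\PP$ expressed in these variables. Let $|\PP|$ be the largest absolute value of a coefficient of $\tilde\PP$. Two facts follow from the definition.
\begin{itemize}
\item The terms of degree $j-1$ in $\PP^{\rm DK}$ have size $|\cdot|\lesssim\e^{\nu_j}\lambda^{-C_j}$.
\item If $\deg\PP\le j-1$ and $|\PP|\le\e^{\nu_j+c}$, then the coefficients of $\PP$ are at most $\e^c$.
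\end{itemize}
All our polynomials $\PP$ have bounded degree, involve boundedly many derivatives, and transform as vectors under coordinate reflections. Let $X^0$ be the analogue of $X$ for $u^0$ and $w^0=\sqrt{2\ab}\,\xi$.

\begin{proposition}\label{prop:well}
If $|\PP|\prec g$, then \eqref{eq:u} has a unique solution for large $N$. It is adapted to $\F_t=\sigma(Z,Z^0,\xi|_{(-\infty,t]})$, and its law is invariant under space-time translations and coordinate reflections. For $\lambda$-regular $\varphi$, and at each space-time point,
\begin{equation}\label{eq:close}
|u(\varphi)-u^0(\varphi)|+|X-X^0|\prec|\PP|+N^{-1/4},\qquad[X]\approx X.
\end{equation}
The density $\rho$ is smooth, has mass $M$, and is positive on a bounded time interval outside an event of negligible probability.
\end{proposition}

\begin{proof}
The gradient of the heat kernel is integrable on $\R_+\times\T^d$. Hence $X$ is the sum of its value for $h=0$ and a causal convolution $\mathcal Kh$, whose kernel is bounded in $L^1$. The map $x\mapsto\tilde\PP([x])$ has supremum and Lipschitz constant $\prec|\PP|$. So the equation for $h$ is a contraction in $L^\infty(\R\times\T^d)$ for each realization. Adaptedness and the symmetries pass from the Picard iterates to the limit. The bound $\|h\|_\infty\prec|\PP|$ gives the first part of \eqref{eq:close}. The second follows because $X^0$ is Gaussian with bounded variance and $Z$ has uniform exponential tails. Finally, by Sobolev embedding, $\sup|\rho-1|\prec N^{-1/2}\lambda^{-d/2}$ on bounded time intervals.
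\end{proof}

\subsection{Hydrodynamic fields}

Fix a smooth probability density $\vartheta$ on $[-3,-2]$ and a smooth cutoff $1_{B_2}\le\chi\le1_{B_3}$. For $r=2bs$, let $\GG_s^q$ be the set of Wick monomials of degree at most $q$ in the variables $u(\psi_j)$, where
\[
\psi_j(t,x)=s^{-2}\vartheta(t/s^2)\,r^{-d/2}\chi(x/r)(x/r)^j,\qquad j\in\mathbb N_0^d,\ |j|\le q.
\]
These observables record finitely many local moments of the field shortly before time $-s^2$. We also put $\NN_s(R)=\|\E[R\,|\,\F_{-s^2}]\|_{L^2}$.

\begin{definition}\label{def:hyd}
Let $u=u_N$ be centered adapted random distributions on $\R\times\T^d$, with laws invariant under translations and coordinate reflections. Suppose that the total mass of $u$ is constant in time and distributed as $Z$. We call $u$ \emph{hydrodynamic} if the following hold for $\lambda$-regular polynomials $R,G$ and $\lambda\le s\le\lambda^{1/4}$.
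\begin{enumerate}
\item[(H1)] $\E R-\E_0R\prec g$.
\item[(H2)] If $R$ is supported in $C_s$ and $G$ in $\{t\le s^2\}\setminus C_{4bs}$, then $\E[RG]\approx\E\big[\E[R|\F_{-s^2}]\,G\big]$.
\item[(H3)] For each $\gamma>0$ there is $q$ with the following property. If $s'=s\e^{-\gamma}\le\lambda^{1/4}$, and $R$ is supported in $C_s$ and orthogonal to $\GG^q_s$, then $\NN_{s'}(R)\prec g\,\NN_s(R)+N^{-p}$ for every $p$.
\end{enumerate}
\end{definition}

For a polynomial $G$ and a time $t_*$, let $G_*$ denote the chaos expansion of $\E_0[G|u(t_*)]$, regarded as a vector in the Fock space over $L^2(\T^d)$.

\begin{lemma}\label{lem:gauss}
Let $t_*\in[-2s^2,-s^2]$, $s'=s\e^{-\gamma}$ and $t\in[s'^2/2,s'^2]$. If $q=q(\gamma)$ is large, then every $F$ in the Fock space over $L^2(B_r)$ satisfies
\[
\|\Gamma(P_t)F\|\prec\max_{G\in\GG_s^q}|\langle F,G_*\rangle|+\e\|F\|.
\]
\end{lemma}

\begin{proof}
The vectors $G_*$ are symmetric tensor products of the functions $\int P_{t_*-t'}\psi_j(t')dt'$. On $B_r$, up to negligible errors, these functions equal $r^{-d/2}(x/r)^j$ plus lower powers with bounded coefficients. Let $\Pi$ be the orthogonal projection in $L^2(B_r)$ onto polynomials of degree at most $q$. The first term on the right therefore controls $\Gamma(\Pi)F$ in the chaoses of order at most $q$. The heat kernel bounds and Taylor's formula give $\|P_t1_{B_r}\|\lesssim(r/s')^{1/2}$ and $\|P_t(1_{B_r}-\Pi)\|\lesssim(r/s')^q$. So the rest of $F$ contributes at most $C_q(r/s')^{q/2}\|F\|$.
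\end{proof}

\begin{proposition}\label{prop:spde}
If $|\PP|\prec g$, the solution of \eqref{eq:u} is hydrodynamic.
\end{proposition}

\begin{proof}
(H1) follows from \eqref{eq:close}. Put $t_0=-s^2$, $t_*=t_0-\lambda^2$, and
\[
\Xi_-=\big(u(t_*),\,w|_{[t_*,t_0]}\big),\qquad\Xi_+=\xi|_{[t_0,s^2]}.
\]
On $[t_0,s^2]$, both $u$ and $X$ are linear functionals of $\Xi_-$, $\Xi_+$ and $h1_{\{t>t_0\}}$. Their kernels have Gaussian tails at scale $s$, so cutting them at distance $cbs$ causes negligible errors for any fixed $c>0$. Substitute $h\approx\tilde\PP(X)$ a bounded number of times and drop the remaining $h$. For each $p$, this represents any polynomial supported in $[t_0,s^2]\times U$, up to $O_\prec(N^{-p})$, as a polynomial of bounded degree in the restrictions of $\Xi_\pm$ to the $bs$-neighbourhood of $U$.

For (H2), split each test function in $G$ at time $t_0$. The earlier parts are $\F_{t_0}$-measurable. The later parts and $R$ depend on disjoint portions of $\Xi_+$, so they are conditionally independent given $\F_{t_0}$, up to the errors above.

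For (H3), integrate out $\Xi_+$ to obtain $\E[R|\F_{t_0}]=F(\Xi_-)+O_\prec(N^{-p})$. Here $F$ is a polynomial functional of bounded degree that depends only on $B_r$. The analogue $\Xi_-^0$ of $\Xi_-$ for $u^0$ is a white noise up to a constant matrix, and $\|\Xi_--\Xi^0_-\|_{L^2}\prec g$. By Gaussian hypercontractivity, the Hilbert--Schmidt norms of the derivatives of $F$ at $\Xi^0_-$ are bounded in $L^4$ by $C\|F(\Xi^0_-)\|_{L^2}$. Taylor's formula gives
\[
\|F(\Xi_-)-F(\Xi^0_-)\|_{L^2}\prec g\|F(\Xi^0_-)\|_{L^2},\qquad\text{so}\quad\|F(\Xi_-^0)\|_{L^2}\prec\NN_s(R)+N^{-p}.
\]
The variable $F'=\E[F(\Xi^0_-)|\F_{t_*}]$ is a function of $u^0(t_*)|_{B_r}$. Up to errors $O_\prec(g\NN_s(R)+N^{-p})$, we have $\langle F',G_*\rangle=\E[RG]=0$ for $G\in\GG_s^q$, and $\NN_{s'}(R)=\|\Gamma(P_{s'^2+t_*})F'\|$. Now apply Lemma~\ref{lem:gauss}.
\end{proof}

\subsection{The particle system}\label{sec:particles}

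Here $u=\sqrt N(\mu^N-1)$, with the natural filtration. We identify the Poisson $L^2$ space with the Fock space over $L^2(\T^d)$, see \cite{LP}. The annihilation operator $D_x$ is $\sqrt N$ times the change caused by adding a particle at $x$. Conditional expectation on the configuration in $U$ is $\Gamma(1_U)$. By Mecke's formula the Dirichlet form is
\[
\EE(F,G)=\int_{\T^d}\E[\nabla_xD_xF\cdot a_x\nabla_xD_xG]\,dx,
\]
where $a_x$ is the mobility of a particle added at $x$. Let $A$ be the associated operator and $T_t=e^{-tA}$. Replacing $a_x$ by $\ab$ gives $\bar\EE$, $\bar A=d\Gamma(-\Lb)$ and $\bar T_t=\Gamma(P_t)$. Constants in this subsection depend on $a$ only through $\Lambda$ and $r_0$.

\begin{lemma}\label{lem:loc}
Let $\lambda\le s\le\lambda^{1/4}$ and $t\le s^2$, and let $U^+$ denote the $cbs$-neighbourhood of $U$ for a fixed $c>0$. Let $F,F'\prec N^C$ depend only on the configuration in $U$ and $U'$, respectively.
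\begin{enumerate}
\item[(a)] $T_tF\approx\Gamma(1_{U^+})T_tF$.
\item[(b)] If $U^+\cap U'^+=\emptyset$, then $T_t(FF')\approx T_tF\cdot T_tF'$.
\item[(c)] If $U$ is a ball, $T_tF$ changes negligibly when $\T^d$ is replaced by a smaller torus containing $(U^+)^+$, with the same intensity and interaction.
\end{enumerate}
\end{lemma}

\begin{proof}
By interpolation it suffices to prove the claims in $L^1$. Put $\varpi=\operatorname{dist}(\cdot,U)/s$. Let $V$ multiply the chaos kernels by $\exp(c_0\max_i\varpi(x_i))$, so that $VF=F$. Then $D_xV=V_xD_x$, where $V_x$ includes $\varpi(x)$ in the maximum, and
\[
\nabla D_x(V^{\pm1}G)=V_x^{\pm1}(\nabla D_xG\pm c_0J_xD_xG),\qquad J_x=\nabla\varpi(x)1_{\{\varpi(x)>\max_i\varpi(x_i)\}}.
\]
At most one variable attains a strict maximum, so $\int\|J_xD_xG\|^2dx\le s^{-2}\|G\|^2$. The operator $a_x$ acts only on the tensor factor belonging to $B_{r_0\e}(x)$. Omitting the variables in this ball from $V_x$ gives an operator that commutes with $a_x$, and it changes $V_x$ by a factor $e^{O(c_0\e/s)}$. Hence $\|V_xa_xV_x^{-1}-a_x\|\lesssim c_0$, and
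\begin{equation}\label{eq:agmon}
|\EE(G,V^2G)-\EE(VG,VG)|\lesssim c_0\big(\EE(VG,VG)+s^{-2}\|VG\|^2\big).
\end{equation}
Fix $c_0$ small. Gronwall's lemma gives
\[
\sup_{t\le s^2}\|VT_tF\|^2+\int_0^{s^2}\!\!\int\|V_x\nabla D_xT_tF\|^2dx\,dt\lesssim\|F\|^2.
\]
This proves (a), and it shows that $\nabla D_xT_tF$ is negligible in $L^2$ for $x\notin U^+$. Claim (b) then follows from
\[
\|T_t(FF')-T_tF\,T_tF'\|_{L^1}\le2\Lambda\int_0^t\!\!\int\E|\nabla D_xT_{t'}F||\nabla D_xT_{t'}F'|\,dx\,dt',
\]
which is the usual carr\'e du champ formula.

For (c), let $H=(z+A)^{-1}F$ with $|z|\ge s^{-2}$ and $|\arg z|\le3\pi/4$. By \eqref{eq:agmon}, $|z|\|VH\|^2+\EE(VH,VH)\lesssim|z|^{-1}\|F\|^2$. A Lipschitz cutoff in $\max_i\varpi(x_i)$ thus changes $H$ negligibly in the energy norm and moves it into the Fock space over $L^2(U^+)$. By C\'ea's lemma, $H$ is negligibly close to the Galerkin solution in that space, which is the same on both tori. Integrate over a contour in $z$ with $|z|\ge1/t$.
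\end{proof}

We recall the input from \cite{GGM}. Let $\square$ be a cube of side $l=2r_03^j\e$. The space $\mathscr H^1(\square)$ consists of functions with square integrable gradient in the particles inside $\square$. Its subspace $\mathscr H^1_0(\square)$ is the closure of the smooth functions that depend only on a compact subset of $\square$. Define
\begin{align*}
p\cdot\ab(\square)p&=\min_{\phi\in\mathscr H^1_0(\square)}l^{-d}\int_\square\E[(p+\nabla D_x\phi)\cdot a_x(p+\nabla D_x\phi)]\,dx,\\
q\cdot\ab_*(\square)^{-1}q&=\max_{\psi\in\mathscr H^1(\square)}l^{-d}\int_\square\E[2q\cdot\nabla D_x\psi-\nabla D_x\psi\cdot a_x\nabla D_x\psi]\,dx.
\end{align*}
The matrix $\ab$ is their common limit as $j\to\infty$, and $\ab(\rho)$ is defined in the same way with intensity $\rho N$. By \cite{GGM} (see also \cite[Section 2]{GGMN}),
\[
|\ab(\square)-\ab|+|\ab_*(\square)-\ab|\le C(\e/l)^{2\theta_0},
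\]
where $C$ and $\theta_0>0$ depend only on $d,\Lambda,r_0$. For $q=\ab p$, the first variation of $\psi$ shows that the averaged energy of $p+\nabla D\phi-\nabla D\psi$ equals $p\cdot\ab(\square)p-2p\cdot q+q\cdot\ab_*(\square)^{-1}q$. Using the first variation once more, we get for $|p|=1$ and all $G\in\mathscr H^1(\square)$
\begin{equation}\label{eq:flux}
\Big|\int_\square\E[(a_x(p+\nabla D_x\phi)-\ab p)\cdot\nabla D_xG]\Big|\lesssim(\e/l)^{\theta_0}l^{d/2}\Big(\int_\square\|\nabla D_xG\|^2\Big)^{1/2}.
\end{equation}
We normalize $\E\phi=0$. The Poincar\'e inequality in $\mathscr H^1_0$ \cite[Section 3.1]{GGM} gives $\|\phi\|^2\lesssim l^{d+2}$.

\begin{lemma}\label{lem:hom}
There is $\theta_1>0$ such that $\|(T_t-\bar T_t)F\|\lesssim n(\e^2/t)^{\theta_1}\|F\|$ for all $t\le1$, all $n\ge1$ and all $F$ of chaos degree at most $n$.
\end{lemma}

\begin{proof}
Let $|\arg z|\le3\pi/4$, $\ell=|z|^{-1/2}\le1$ and $H=(z+\bar A)^{-1}F$. By contour integration it suffices to prove
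\begin{equation}\label{eq:res}
\|(z+A)^{-1}F-H\|\lesssim n(\e/\ell)^{2\theta_1}\ell^2\|F\|,
\end{equation}
and we may assume that $\ell/\e$ is large. With $Q=\ell\|F\|$, the spectral theorem gives
\[
\int\|\nabla D_xH\|^2+\ell^2\int\|\nabla^2D_xH\|^2+\ell^2\iint\|\nabla_x\nabla_yD_xD_yH\|^2\lesssim Q^2 .
\]
Tile the torus by cubes of side $l\asymp\sqrt{\e\ell}$, apart from $d$ strips of width at most $l$. Take cutoffs $1_{3\square}\le\chi_\square\le1_{5\square}$ with gradient $O(1/l)$. Let $\phi_\square$ be the vector of minimizers for the coordinate directions, and put
\[
c_\square=\Gamma(1-\chi_\square)\,l^{-d}\!\int_\square\nabla D_xH\,dx,\qquad\tilde H=H+\sum_\square\phi_\square\cdot c_\square .
\]
The vector $c_\square$ does not depend on the configuration in $3\square$. We use three elementary facts:
\begin{gather*}
\|G-\Gamma(1-\chi_\square)G\|^2\le\int_{5\square}\|D_yG\|^2dy,\qquad D_y\Gamma(1-\chi_\square)=(1-\chi_\square(y))\Gamma(1-\chi_\square)D_y,\\
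\int_{\text{strip of width }Cl}|G|^2\lesssim\frac l\ell\int_{\T^d}(|G|^2+\ell^2|\nabla G|^2).
\end{gather*}
Apply the last one in $x$ on the strips, and in $y$ on $\{|x-y|\le Cl\}$. Together with Poincar\'e's inequality on each cube and $\int\|D_yG\|^2dy\le n\|G\|^2$ for $G$ of degree at most $n$, this gives
\begin{equation}\label{eq:twoscale}
\int_{\rm strips}\|\nabla D_xH\|^2+\sum_\square\int_\square\|\nabla D_xH-c_\square\|^2+\sum_\square l^{d+2}\int\|\nabla D_yc_\square\|^2dy\lesssim\frac{nl}\ell Q^2 .
\end{equation}
If $G_\square$ has degree at most $n$ and does not depend on $\square$, then
\[
\Big\|\sum_\square\phi_\square G_\square\Big\|^2\le(n+1)\sum_\square\|\phi_\square\|^2\|G_\square\|^2.
\]
To see this, decompose Fock space according to the set of occupied cubes. In each component of $\phi_\square G_\square$, this set contains $\square$ and has at most $n+1$ elements.

It follows that $\|\tilde H-H\|\lesssim nlQ$. By \eqref{eq:twoscale}, it also follows that $\nabla D_x\tilde H$ differs in $L^2$ by $O(n(l/\ell)^{1/2}Q)$ from $\sum_\square1_\square(x)(\mathrm{Id}+\nabla D_x\phi_\square)c_\square$. Now apply \eqref{eq:flux} to the conditional expectation of $c_\square G$ given the configuration in $3\square$, and sum over the cubes. We obtain
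\[
|\EE(\tilde H,G)-\bar\EE(H,G)|\lesssim\big((\e/l)^{\theta_0}+n(l/\ell)^{1/2}\big)\,Q\,\EE(G,G)^{1/2}.
\]
Take $G=(z+A)^{-1}F-\tilde H$ and use the coercivity of $z\|G\|^2+\EE(G,G)$. This proves \eqref{eq:res}.
\end{proof}

\begin{proposition}\label{prop:particles}
There is $\theta=\theta(d,\Lambda,r_0)\in(0,1/4]$ such that the particle field satisfies (H1)--(H3) with $\e^\theta$ in place of $g$.
\end{proposition}

\begin{proof}
Let $R$ be a product of $\lambda$-regular linear statistics supported after a time $t_*$. Then $\E[R|\F_{t_*}]$ is an integral, over ordered times, of expressions
\begin{equation}\label{eq:chain}
T_{t_1-t_*}\,u(\psi_1)\,T_{t_2-t_1}\,u(\psi_2)\cdots u(\psi_m),
\end{equation}
where the $\psi_i$ are time slices of the test functions. Put $|\psi|=\|\psi\|_2+N^{-1/4}\|\psi\|_\infty$. Regularity and $\lambda\ge\e^{1/4}$ give $\int|\varphi(t)|dt\prec1$ and $\sup_t|\varphi(t)|\prec\lambda^{-2}$. By Rosenthal's inequality, \eqref{eq:chain} is $O(\prod|\psi_i|)$ in every $L^p$.

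Multiplication by $u(\psi)$ is the sum of the Gaussian field operator and $N^{-1/2}d\Gamma(\psi)$. The latter is $O(N^{-1/4}|\psi|)$ on vectors of bounded degree. The same formula shows inductively that a multiple integral with kernel $\psi_1\otimes\dots\otimes\psi_j$ is $O(\prod|\psi_i|)$ in every $L^p$.

Replace the operators in \eqref{eq:chain} by their Gaussian counterparts, starting from the right. The times for which some gap is below $\e$ contribute $O_\prec(\e\lambda^{-2})$. For the others, Lemma~\ref{lem:hom} applies, after cutting long gaps into $O_\prec(1)$ pieces. The total error in $L^1$ is bounded by a fixed positive power of $\e$. Interpolation with $L^4$ gives, for some $\theta_2>0$,
\begin{equation}\label{eq:cond}
\|\E[R|\mu^N_{t_*}]-R_*\|\prec\e^{\theta_2}.
\end{equation}
By reversibility this also holds if $R$ is supported before $t_*$. Taking expectations proves (H1). For (H2), split the test functions of $G$ at time $-s^2$ and apply Lemma~\ref{lem:loc}(a),(b) successively in \eqref{eq:chain}.

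For (H3), Lemma~\ref{lem:loc}(a) lets us replace $\E[R|\F_{-s^2}]$ by a vector $F$ in the Fock space over $L^2(B_r)$. We omit negligible errors. The Markov property and \eqref{eq:cond} give $\langle F,G_*\rangle\prec\e^{\theta_2}\|F\|$ for $G\in\GG_s^q$. So Lemma~\ref{lem:gauss} bounds $\bar T_tF$ for $t=s'^2-s^2$. With $n=\lceil\e^{-\theta_1/2}\rceil$, Lemma~\ref{lem:hom} bounds $(T_t-\bar T_t)F_{\le n}$ by $C\e^{\theta_1/2}\|F\|$.

It remains to treat $F_{>n}$. A function supported in $B_r$ has at least half of its Fourier mass at frequencies $\gtrsim1/r$, so $\|1_{B_r}e^{t'\Delta}1_{B_r}\|\le1-c\min(t'/r^2,1)$. Since $A\ge d\Gamma(-\Delta)$ and $t\ge r^2$,
\[
\|T_tF_{>n}\|^2\le\big\langle F_{>n},(1+t\,d\Gamma(-\Delta))^{-1}F_{>n}\big\rangle\le\|F\|^2\int_0^\infty e^{-y}(1-c\min(y,1))^n\,dy\lesssim\frac{\|F\|^2}n .
\]
Thus $\theta=\min(\theta_1/4,\theta_2,1/4)$ works.
\end{proof}

\section{Comparison of hydrodynamic fields}\label{sec:comp}

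Consider two hydrodynamic fields with expectations $\E_1,\E_2$, and put $\D=\E_1-\E_2$. Let $\D\kappa_m$ be the difference of their $m$-th cumulants. The fields \emph{agree to order $\eta$ at scale $s$} if $\D R\prec\eta$ for all $s$-regular polynomials. By polarization it is enough to check this for Wick powers, or for cumulants. In this section we assume such an agreement, with $s\ge\lambda$ and with $\eta\le g$ a power of $\e$.

A Wick moment is a sum over partitions of products of cumulants, from which the Gaussian values are subtracted. By (H1), for $s$-regular test functions,
\begin{equation}\label{eq:wick}
\D\,\wick{u(\varphi_1)\cdots u(\varphi_m)}=\D\kappa_m(\varphi_1,\dots,\varphi_m)+O_\prec(g\eta).
\end{equation}
We write $Z$ for the mass of either field, and $\zeta(f)=-u((\partial_t+\Lb)f)$. For \eqref{eq:u} we have $\zeta(f)=\langle w,\nabla f\rangle$. Under $\E_0$, the variable $\zeta(f)$ is therefore independent of $Z$, of the field before the support of $f$, and of any $\zeta(f')$ with disjoint support.

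\begin{lemma}\label{lem:BG}
Let $s\le\sigma$ and $\sigma'=\sigma\e^{-\gamma}\le\lambda^{1/4}$. Let $F$ be a non-empty $s$-regular Wick product of variables $\zeta(f_i)$ with $f_i$ supported in $C_\sigma$. Let $G$ be an $s$-regular Wick product supported in $\{t\le\sigma^2\}\setminus C_{\sigma'}$. Suppose that $\D\prec\eta'$ on $s$-regular Wick products of degree $\deg F+\deg G$ supported in $C_{\sigma'}$, where $\eta'\ge g\eta$. Then
\[
\D(FG)=\E_0[QG]+O_\prec(g\eta).
\]
Here $Q$ is a combination of a fixed finite family of $s$-regular Wick monomials of degree $\deg G$, supported in $C_{\sigma'}$. Its coefficients are $\prec\eta'$, are linear in $F$, and depend on $G$ only through its degree.
\end{lemma}

\begin{proof}
Choose $n$ with $g^n\le g\eta$. Put $\sigma_j=\sigma\e^{-j\gamma/2n}$, and take $q=q(\gamma/2n)$ from (H3) for both fields. Let $\chi_0\ge0$ be a product of a bump function in time and one in space, supported in $C_1$. Let $\mathcal O_j$ be the set of Wick monomials of degree at most $q$ in the statistics with test functions
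\[
\sigma_j^{-2-d/2}\chi_0(t/\sigma_j^2,x/\sigma_j)(x/\sigma_j)^i,\qquad|i|\le q.
\]
Consider the $\E_0$-covariance matrix of these statistics with those that generate $\GG_j:=\GG^q_{\sigma_j}$. Up to negligible errors, it is a fixed Gram matrix times a triangular matrix with bounded entries, whose diagonal entries are powers of $2b$. Its inverse is thus $\prec1$. The matrix $(\E_0[OG'])_{O\in\mathcal O_j,G'\in\GG_j}$ is the direct sum of its symmetric powers, so its inverse is $\prec1$ too. By (H1), the same holds with $\E_1$ or $\E_2$.

For $i=1,2$ and $j<n$ we can therefore define $Q^i_j\in\operatorname{span}\mathcal O_j$ recursively by
\begin{equation}\label{eq:orth}
R^i_0=F,\qquad R^i_{j+1}=R^i_j-Q^i_j,\qquad\E_i[R^i_{j+1}G']=0\quad\text{for }G'\in\GG_j.
\end{equation}
The elements of $\GG_j$ are $\F_{-\sigma_j^2}$-measurable, so the coefficients of $Q^i_j$ are $\prec\NN_{\sigma_j}(R^i_j)$. By (H3),
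\[
\NN_{\sigma_{j+1}}(R^i_{j+1})\prec g\,\NN_{\sigma_j}(R^i_j)+N^{-p},
\]
and hence $\NN_{\sigma_n}(R^i_n)\prec g^n$. With $Q^i=\sum_jQ^i_j$, property (H2) now gives
\[
\E_i[FG]=\E_i[Q^iG]+O_\prec(g\eta).
\]
Since $\E_0[FG']=0$ for $G'\in\GG_j$, the coefficients of $Q^i$ are $\prec g$. Subtracting the two systems \eqref{eq:orth} shows first that the coefficients of $Q^1-Q^2$ are $\prec\eta$, and then that
\begin{equation}\label{eq:tri}
\sum_{l\le j}\E_0[(Q^1_l-Q^2_l)G']=\D(FG')+O_\prec(g\eta),\qquad G'\in\GG_j .
\end{equation}
Consequently
\[
\D(FG)=\D(Q^1G)+\E_2[(Q^1-Q^2)G]+O_\prec(g\eta)=\E_0[(Q^1-Q^2)G]+O_\prec(g\eta).
\]
Only the part $Q$ of $Q^1-Q^2$ of Wick degree $\deg G$ contributes. The triangular system \eqref{eq:tri} preserves Wick degrees, and each $FG'$ is a Wick product supported in $C_{\sigma'}$. So the coefficients of $Q$ are $\prec\eta'$.
\end{proof}

The difference of the two fields will be expressed through pairs $(f,v)$ such as \eqref{eq:fv}, which satisfy
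\begin{equation}\label{eq:shell}
(\partial_t-\Lb)v=-2\Lb f .
\end{equation}
A \emph{local term} of degree $m\ge2$ is a homogeneous polynomial $P$ in the derivatives of $f$ and $v$ in which every monomial contains $f$. The \emph{dimension} of a monomial is the sum of $d/2+|\alpha|$ over its factors. Two local terms are \emph{equivalent} if they differ by total derivatives and by use of \eqref{eq:shell}.

We call $P$ \emph{conservative} if it is invariant under coordinate reflections and every factor $f$ carries a space derivative. The number of space derivatives in each monomial is then even and positive, so all dimensions are at least $md/2+2$.

We call $P$ \emph{neutral} if the derivative of $\int P$ in each direction $(c(t),0)$, $c\in C_c^\infty(\R)$, vanishes at each pair $((\partial_t-\Lb)H,-2\Lb H)$ with $H\in C_c^\infty(\R^{1+d})$. For $m=2$ we require in addition that the monomial $fv$ be absent.

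\begin{lemma}\label{lem:alg}
A neutral, reflection invariant local term is equivalent to a conservative one. The latter can be chosen linearly and with the dimensions preserved.
\end{lemma}

\begin{proof}
By scaling we may treat each dimension separately, and linearity is then obtained by choosing a basis. Use \eqref{eq:shell} to remove all time derivatives of $v$. Write the symmetric multilinear form of $P$ as
\[
\sum_{I\ne\emptyset}\Pi_I\big((\omega_i)_{i\in I},p_1,\dots,p_m\big)\prod_{i\in I}f_i\prod_{j\notin I}v_j ,
\]
where $\omega_i$ and $p_i$ stand for $\partial_t$ and $\nabla$ acting on the $i$-th factor. With $q_i=p_i\cdot\ab p_i$, neutrality says that
\begin{equation}\label{eq:neutral}
\sum_{I\ni1}\Pi_I\prod_{i\in I\setminus\{1\}}(\omega_i-q_i)\prod_{j\notin I}(-2q_j)=0\qquad\text{on }\Big\{p_1=0,\ \sum p_i=0,\ \sum\omega_i=0\Big\}.
\end{equation}
Let $I\ni1$ be a set of minimal size with $\Pi_I\ne0$, and suppose first that $|I|<m$. Put
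\[
\mathcal X=\Big\{\sum_ip_i=0,\ \sum_{i\in I}\omega_i+\sum_{j\notin I}q_j=0\Big\}.
\]
This is an affine space, on which the $p_i$, $i\in I$, are part of a system of coordinates. Setting $\omega_j=q_j$ for $j\notin I$ in \eqref{eq:neutral} leaves only the term $I$. For $m\ge3$ the accompanying product is not identically zero, so $\Pi_I$ vanishes on $\mathcal X\cap\{p_1=0\}$. For $m=2$ the same conclusion is the extra condition on $fv$. By symmetry it holds for every $p_i$, $i\in I$.

On $\mathcal X$, therefore, $\Pi_I$ equals a polynomial whose monomials contain a component of each $p_i$, $i\in I$. The difference lies in the ideal generated by the equations of $\mathcal X$. By \eqref{eq:shell} it corresponds to total derivatives plus terms with $|I|+1$ factors $f$. After averaging over permutations and reflections, we can thus subtract a conservative term and increase the minimal size. The remainder is again neutral and invariant.

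It remains to treat $|I|=m$. Work on $\{\sum\omega_i=0\}$ and consider each coefficient in $\omega$ separately. This is a polynomial $\Pi$ on $\{\sum p_i=0\}$ that vanishes whenever some $p_i=0$. Let $J_i$ be the ideal generated by the components of $p_i$. We must show that $\Pi\in J_1\cdots J_m$. For non-zero ideals generated by linear forms, \cite[Lemma 3.2]{CH} states that
\[
J_1\cdots J_m=\bigcap_{\emptyset\ne B\subset\{1,\dots,m\}}\Big(\sum_{i\in B}J_i\Big)^{|B|}.
\]
For a proper subset $B$ the $p_i$, $i\in B$, are independent coordinates, so $\Pi\in\prod_{i\in B}J_i$. We only need to exclude terms of degree below $m$. These terms constitute a multilinear form in $p_1,\dots,p_{m-1}$ that vanishes when $p_{m-1}=-\sum_{i<m-1}p_i$. Separating degrees, we see that it vanishes when $p_{m-1}=p_i$ for some $i<m-1$, so it is alternating. An alternating form that is invariant under all coordinate reflections is zero.
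\end{proof}

\begin{proposition}\label{prop:vertex}
Let $\sigma=s\e^{-\gamma}\le\lambda^{1/4}$ and $\sigma\le S=\e^c$, with $\gamma,c>0$. Let $m\ge2$ and $L>0$. Suppose that $\D\kappa_m\prec\eta'$ on $s$-regular test functions supported in $C_\sigma$, where $\eta'\ge g\eta$. Put
\[
\err=\lambda^{-3d-4}\,\eta\,\big(g+(\sigma/S)^L\big).
\]
Then there is a conservative term $P$ of degree $m$, with dimensions below $L$, such that
\begin{equation}\label{eq:vertex}
\D\kappa_m(\varphi,\dots,\varphi)=\iint P(f,v)+O_\prec(\err)
\end{equation}
for all $S$-regular $\varphi$, with $f,v$ as in \eqref{eq:fv}. A monomial of dimension $\ell$ has a coefficient $\prec s^{-d-2}\eta'\sigma^\ell+\err\,S^\ell$.
\end{proposition}

\begin{proof}
We have $u(\varphi)=\zeta(f)+\bar\varphi Z$, and the exponential tail of $f$ can be cut off with negligible error. So we consider all $Y=\zeta(f)+yZ$ such that $y\prec1$, $f$ is supported in $|t|\prec1$, and $(\partial_t+\Lb)f$ is $S$-regular. Put $v(z)=\E_0[u(z)Y]$. Then \eqref{eq:shell} holds. Moreover $\partial^\alpha f$ and $\partial^\alpha v$ are $\prec S^{-|\alpha|}$ in $L^\infty_tL^2_x$ and $\prec S^{-d/2-|\alpha|}$ pointwise.

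\emph{Step 1: localization.} Let $\Theta$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put $\Theta_\tau(t)=\Theta((t-\tau)/s^2)$ and $Y_\tau=\zeta(\Theta_\tau f)+yZ$. Differentiate in $\tau$ and insert a continuous partition of unity in space. This gives
\begin{equation}\label{eq:tele}
\wick{Y^m}=\wick{(yZ)^m}+ms^{-d-2}\int\wick{\zeta(\chi_zf)\,Y_\tau^{m-1}}\,dz,\qquad z=(\tau,x),
\end{equation}
where $\chi_z$ is the translate of a bump function at scale $s$ supported in $C_s$. The first term has the same expectation for both fields. By stationarity it suffices to study the integrand at $z=0$.

Let $\sigma_j=s\e^{-j\gamma/(m+2)}$, and take smooth cutoffs $1_{C_{\sigma_j}}\le\pi_j\le1_{C_{2\sigma_j}}$ at scale $\sigma_j$. Decompose each of the $m-1$ factors $Y_0$ according to
\[
1=\pi_0+\sum_{j=1}^m(\pi_j-\pi_{j-1})+(1-\pi_m),
\]
and attach $yZ$ to the last piece. All pieces are $s$-regular. In each resulting product, at least one of the $m$ shells $\pi_j-\pi_{j-1}$ does not occur. The factors inside the first such shell are $\E_0$-independent of those outside, so the Wick product splits as $FG$. We represent $Z$ by a test function in the distant past. Lemma~\ref{lem:BG} and \eqref{eq:wick} then give $\D(FG)=\E_0[QG]+O_\prec(g\eta)$.

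The expectation $\E_0[QG]$ is a sum of products of covariances between the outer pieces and statistics $u(o)$ supported in $C_{\sigma_m}$. For a shell, the covariance depends only on $f|_{C_\sigma}$. For the last piece it equals
\[
\langle o,v\rangle-\E_0[u(o)\zeta(f')],\qquad f'=(1-\Theta_0+\Theta_0\pi_m)f .
\]
Now $\E_0[u(t)\zeta(f')]=-2\int_{-\infty}^tP_{t-r}\Lb f'(r)\,dr$, and $f'$ vanishes before time $-4\sigma_m^2$. So $f'$ may be multiplied by $\pi_{m+1}$ with negligible error.

Thus, up to $O_\prec(g\eta)$, the value of $\D$ on the integrand is an $m$-linear form in $(f,v)|_{C_\sigma}$, evaluated on the diagonal. Its first argument enters only through $f$. The form is $\prec\min(\eta,\eta')$ on arguments whose derivatives of order $\alpha$ are $\prec\sigma^{-d/2-|\alpha|}$ on $C_\sigma$.

\emph{Step 2: Taylor expansion.} Expand $f$ and $v$ at $z$. In the above normalization, a Taylor term or remainder of order $|\alpha|$ has size $(\sigma/S)^{d/2+|\alpha|}$. Keep the products of dimension below $L$ and integrate in \eqref{eq:tele}. We get
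\begin{equation}\label{eq:P0}
\D\,\wick{Y^m}=\iint P^0(f,v)+O_\prec(\err_0),\qquad\err_0=s^{-d-2}\eta\big(g+(\sigma/S)^L\big),
\end{equation}
where $P^0$ is a local term with coefficients $\prec s^{-d-2}\eta'\sigma^\ell$. By averaging, $P^0$ can be taken reflection invariant.

\emph{Step 3: conservation.} Rescale both fields by $f\mapsto S^{-d/2}f(t/S^2,x/S)$. This turns $P^0$ into a term $\hat P^0$, whose coefficients of dimension $\ell$ are multiplied by $S^{d+2-\ell}$. Conservation of mass gives $\zeta(c(t/S^2))=0$ for $c\in C_c^\infty(\R)$. Insert this variable as one argument in the polarized form of \eqref{eq:P0}. For the other arguments take the rescaled pairs from the definition of neutrality, and for $m=2$ also take $Z$, which corresponds to $(f,v)=(0,1)$. It follows that $\hat P^0$ satisfies each neutrality condition up to $O_\prec(S^{-d/2}\err_0)$.

These are linear conditions on a fixed finite-dimensional space, so finitely many of them suffice. Hence $\hat P^0$ is within $O_\prec(S^{-d/2}\err_0)$ of a neutral invariant term. Replacing it by that term changes the integral in \eqref{eq:P0} by $O_\prec(S^{-3d/2-2}\err_0)=O_\prec(\err)$. Lemma~\ref{lem:alg} and \eqref{eq:wick} finish the proof.
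\end{proof}

The constants in Step 3 are uniform in $\mathrm{Id}\le\ab\le\Lambda\,\mathrm{Id}$, because a diagonal change of coordinates reduces the linear algebra to $\ab=\mathrm{Id}$.

\section{Weak error estimate}\label{sec:weak}

From now on field 1 is the particle field, with cumulants $\kappa_m$, and field 2 solves \eqref{eq:u}, with cumulants $\tilde\kappa_m$.

\subsection{Cumulants of the SPDE}\label{sec:diag}

Write $\PP$ as a finite sum of polynomials of size $|\cdot|\prec g$. A summand of degree at most $j-1$ is called a \emph{vertex of order $j$}. Iterating \eqref{eq:u} and using \eqref{eq:close}, we expand $u(\varphi)$ to any prescribed accuracy as a finite sum over rooted trees of vertices. Their leaves are linear functionals of $\xi$ and $Z$.

By the Leonov--Shiryaev formula, $\tilde\kappa_m$ is then a sum over partitions of the leaves of $m$ rooted trees that connect all $m$ of them. We call these terms \emph{diagrams}. A block of size two is a covariance. A block of size $j\ge3$ comes from the cumulant $\e^{\nu_j}$ of $Z$. We regard it as a \emph{mass vertex} of order $j$ and size $\e^{\nu_j}$.

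\begin{lemma}\label{lem:diag}
For $\lambda$-regular test functions, a diagram is $\prec$ the product of the sizes of its vertices. The orders $j_i$ of its vertices satisfy $\sum_i(j_i-2)\ge m-2$, and in case of equality the diagram is a tree.
\end{lemma}

\begin{proof}
All kernels are $\prec1$ in $L^1$ and all covariances are $\prec1$, which gives the first claim. The number of leaves is $\sum_B|B|\le m+\sum'(j_i-2)$, where $B$ runs over the blocks and $\sum'$ omits the mass vertices. Connectedness gives $\sum_B(|B|-1)\ge m-1$, with equality only for trees. Subtract the first inequality from twice the second.
\end{proof}

Take $\PP=\PP^{\rm DK}_q$ with $q\ge m-1$, and let its homogeneous parts be the vertices. Sum the diagrams with $\sum(j_i-2)=m-2$, with $k_\lambda$ replaced by the Dirac mass. We denote the result by $\e^{\nu_m}\tau_m$. The form $\tau_m$ does not depend on $N$, and this is the form in Theorem~\ref{thm:main}. Below, $\mathbf 1$ is a test function with $u(\mathbf 1)=Z$, and
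\[
\mathcal C_\rho(\varphi)=\rho\iint\big\langle\varphi(t),e^{|t-t'|\nabla\cdot\ab(\rho)\nabla}\varphi(t')\big\rangle\,dt\,dt'.
\]

\begin{lemma}\label{lem:tree}
\emph{(a)} For $s$-regular test functions supported in $C_\sigma$, with $\lambda\le s\le\sigma\prec1$, we have $\tau_m\prec(\sigma/s)^{C_m}s^{-\nu_m}$. Restoring $k_\lambda$ changes $\tau_m$ by at most $(\lambda/s)^{k_0}$ times this bound.

\emph{(b)} If $\varphi$ has spatial mean zero, then $\tau_m(\varphi,\varphi,\mathbf 1,\dots,\mathbf 1)=(\rho\partial_\rho)^{m-2}\mathcal C_\rho(\varphi)|_{\rho=1}$.
\end{lemma}

\begin{proof}
(a) Each vertex of $\PP^{\rm DK}$ has exactly two \emph{flux legs}, namely its output and its factor $\nabla u$ or $w$. All other legs, including the external ones, are \emph{density legs}. A line between two flux legs is a convolution that is bounded on $L^2$. A line with one density end has a kernel $O(|z|^{-d-1})$ that decays exponentially in time, where $|z|$ is the parabolic distance. A line with two density ends has a kernel $O(1+|z|^{-d})$.

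Evaluate the tree from $m-1$ external legs towards the last one. We claim that, up to powers of $\sigma/s$, a branch with $n$ external legs produces a function $F$ with
\[
\|\partial^\alpha F\|_{L^p}\prec s^{-nd/2-|\alpha|-i+(d+2)/p},
\]
where the parameters are as follows:
\begin{itemize}
\item $i=1$ and $2\le p\le\infty$ at a flux leg;
\item $i=2$ and $1\le p\le\infty$ when leaving through a density leg;
\item $i=0$ and $p=\infty$ when arriving at a density leg.
\end{itemize}
The test functions satisfy this, and H\"older's inequality propagates it through the vertices. For a line between flux legs, use the $L^2$ bound and Sobolev embedding. For the other lines, split the kernel at $|z|=s$ and use Young's inequality. A mass vertex produces a constant, the product of the integrals of its inputs, which also obeys the bound. Pairing with the last test function gives $s^{-\nu_m}$. Each replacement of a Dirac mass by $k_\lambda$ causes a relative error $(\lambda/s)^{k_0}$ by the vanishing moments.

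(b) Tilting a Poisson variable exponentially changes its mean. So the joint cumulant of a variable $H$ with $j$ copies of $Z$ is
\begin{equation}\label{eq:tilt}
N^{-j/2}(\rho\partial_\rho)^j\,\E^\rho H\big|_{\rho=1},
\end{equation}
where $NM$ is Poisson$(\rho N)$ under $\E^\rho$. In the formal series that defines $\tau_m$, condition on $M$ and expand around the constant solution $M$. The conditional mean of $u(\varphi)$ vanishes by translation invariance. The conditional variance is that of the equation linearized at $M$, plus $N^{-1}$ times a power series in $M-1$ and $N^{-1}$. Once $k_\lambda$ is removed, the linearized variance is $\mathcal C_M(\varphi)$. Insert this in \eqref{eq:tilt} and take the leading power of $N$.
\end{proof}

\subsection{Construction of the counterterms}

The coefficient $a$ may now range over a set of coefficients that satisfy Assumption~\ref{ass} with the same $\Lambda$ and $r_0$. The counterterms depend on $a$, and all estimates are meant uniformly in $a$.

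In the next two lemmas we assume that $|\PP|\prec g$ and that the fields agree to order $\eta=\e^e$ at scale $s$, with $e\ge\theta$. We also assume
\begin{equation}\label{eq:par}
0<\beta\le\theta/20,\qquad\delta(3d+5+e)\le\beta/5,\qquad\lambda<s<S\le\lambda^{1/2},\qquad S/\lambda=(S/s)^2,
\end{equation}
where $s$ and $S$ are powers of $\e$, and that $k_0$ is large in terms of these exponents. Whenever $(\sigma/S)^L\le\e^{2\beta}$ in Proposition~\ref{prop:vertex}, we then have $\err\prec\eta\e^{7\beta/4}$.

\begin{lemma}\label{lem:correct}
Let $\mathcal A\subset\{2,3,\dots\}$ be finite, and suppose that $\D\kappa_m\prec\eta\e^\beta$ on $S$-regular test functions for all $m\notin\mathcal A$. Then one can add to $\PP$, for each $m\in\mathcal A$, a vertex of order $m$ and size $\prec\eta\e^{-9\beta}$, so that the fields agree to order $\eta\e^\beta$ at scale $S$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:vertex} with $\eta'=\eta$, $\sigma=\sqrt{sS}$ and $(\sigma/S)^L=\e^{2\beta}$. By \eqref{eq:par}, $(S/\lambda)^L=\e^{-8\beta}$. After integration by parts, the conservative term takes the form
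\[
\nabla f\cdot\mathcal Q_m\big(\partial^\alpha v,\partial^\alpha2\ab\nabla f\big).
\]
Here $\mathcal Q_m$ is homogeneous of degree $m-1$, and by averaging it transforms as a vector under reflections. The coefficients that come from dimension $\ell$ are $\prec\lambda^{-d-2}\eta S^\ell$. Add to $\tilde\PP$ the polynomial
\[
\mathcal Q=\sum_{m\in\mathcal A}\frac1{m!}\,\wick{\mathcal Q_m(\partial^\alpha k_\lambda*u,\partial^\alpha k_\lambda*w)} .
\]
In the variables $X$ its coefficients are $\prec\lambda^{-d-2}\eta(S/\lambda)^L\le\eta\e^{-9\beta}\le g$. So the new field is hydrodynamic.

Drive the old and the new equation with the same noise. By the contraction estimate and \eqref{eq:close}, $h$ changes by $\mathcal Q(X^0)+O_\prec(g\eta\e^{-9\beta})$. Note that $g\e^{-9\beta}\le\e^\beta$. Up to $O_\prec(\eta\e^\beta)$, the change of $\E_2\wick{u(\varphi)^m}$ is therefore
\[
m\,\E\big[\wick{u^0(\varphi)^{m-1}}\,\langle\mathcal Q(X^0),\nabla f\rangle\big].
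\]
The covariances of $u^0(\varphi)$ with $u^0$ and $w^0$ are $v$ and $2\ab\nabla f$. By Wick's theorem the change vanishes for $m\notin\mathcal A$. For $m\in\mathcal A$ it equals
\[
\iint\nabla f\cdot\mathcal Q_m(\partial^\alpha k_\lambda*v,\partial^\alpha k_\lambda*2\ab\nabla f).
\]
Removing $k_\lambda$ costs $O_\prec(\lambda^{-d-2}\eta(\lambda/S)^{k_0})$, and what remains cancels the main term in \eqref{eq:vertex}.
\end{proof}

We next show that high cumulants need no counterterm. Let $e_m$ be the supremum of all $e'$ such that, for some $c>0$, we have $\kappa_m\prec\e^{e'}$ on $\e^c$-regular test functions. Testing with $\mathbf 1$ gives $e_m\le\nu_m$.

Let $s=\e^\tau\in[\lambda,\lambda^{1/2}]$ and $\sigma=s\e^{-\gamma}$. For $s$-regular test functions supported in $C_\sigma$, Lemma~\ref{lem:loc}(a),(c), applied in \eqref{eq:chain}, lets us pass to a torus of side $r=10b\sigma$. Rescale that torus to unit size. The result is our particle system with $\e/r$ in place of $\e$, tested against the $(s/r)$-regular functions $r^{2+d/2}\varphi(r^2t,rx)$. Hence on such test functions
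\begin{equation}\label{eq:small}
\kappa_m\prec(\e/s)^{e_m}\e^{-o(1)},\qquad\text{where }o(1)\to0\text{ as }\gamma\to0.
\end{equation}

\begin{lemma}\label{lem:free}
Suppose that $\nu_m\ge e+2\beta$ and that $\tilde\kappa_m\prec\eta\e^{2\beta}$ on $s$-regular test functions. Then $\D\kappa_m\prec\eta\e^\beta$ on $S$-regular test functions.
\end{lemma}

\begin{proof}
By \eqref{eq:small} we may take $\eta'=\e^{(1-\tau)e_m-o(1)}+\eta\e^{2\beta}$ in Proposition~\ref{prop:vertex}. First apply that proposition with $\e^c$ in place of $S$, and with $L$ large but independent of the small parameters $\gamma,c$. All dimensions are at least $md/2+2$, so on $\e^c$-regular test functions
\[
\kappa_m\prec\eta's^{\nu_m}\e^{-L(\gamma+c)}+\eta\e^{7\beta/4}.
\]
Letting $\gamma,c\to0$ gives
\[
e_m\ge\min\{(1-\tau)e_m+\tau\nu_m,\ e+7\beta/4\}.
\]
Since $\tau>0$ and $\nu_m\ge e+2\beta$, this forces $e_m\ge e+7\beta/4$. By \eqref{eq:par}, we can then take $\eta'=\eta\e^{3\beta/2}$ for small $\gamma$. A second application of Proposition~\ref{prop:vertex}, now at scale $S$, gives $\D\kappa_m\prec\lambda^{-d-2}\eta'+\eta\e^{7\beta/4}\prec\eta\e^\beta$.
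\end{proof}

Let $\mathsf S(n)$ be the following statement: there is $c>0$ such that $\kappa_j-\e^{\nu_j}\tau_j\prec\e^{\nu_j+c}$ on $\e^c$-regular test functions for $2\le j\le n$. Proposition~\ref{prop:particles} gives $\mathsf S(2)$. We run the iteration in two situations:
\begin{enumerate}
\item[(A)] $\PP^*=0$ and $\omega=0$. We put $\tau_j^*=0$.
\item[(B)] The coefficient $a$ is fixed, $\mathsf S(n-1)$ holds with constant $c$, $\PP^*=\PP^{\rm DK}_{n-1}$ and $\omega=\min(c,\theta)/4$. We put $\tau_j^*=\tau_j$.
\end{enumerate}

\begin{proposition}\label{prop:iter}
Let $n\ge3$, let $\beta$ be small, $\delta\le\delta_0(n,\beta)$, and $k_0$ large. Put $\vartheta_j=\nu_j+\omega-20(j-2)^2\beta$. In both situations there are vertices $\RR_j$ of order $j$, for $2\le j<n$, with $|\RR_j|\prec g$, and with $|\RR_j|\prec\e^{\vartheta_j-9\beta}$ for $j\ge3$, such that the following holds. For $\PP=\PP^*+\sum_j\RR_j$, the fields agree to order $\e^{\nu_n-30n^2\beta}$ at scale $\lambda^{1/2}$, and
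\[
\tilde\kappa_n=\e^{\nu_n}\tau_n^*+O_\prec(\e^{\vartheta_n+2\beta})\quad\text{on $\lambda^{1/2}$-regular test functions.}
\]
\end{proposition}

\begin{proof}
Let $I$ be the first integer with $\theta+I\beta\ge\nu_n-30n^2\beta$, and put $s_i=\lambda^{1-2^{i-I-1}}$. Then $s_I=\lambda^{1/2}$, and consecutive scales satisfy \eqref{eq:par}. We show by induction that agreement to order $\e^{\theta+i\beta}$ at scale $s_i$ can be achieved. For $i=0$ take $\PP=\PP^*$, and use \eqref{eq:close} and Proposition~\ref{prop:particles}.

At step $i<I$, put $e=\theta+i\beta$ and apply Lemma~\ref{lem:correct} with
\[
\mathcal A=\{2\}\cup\{3\le j<n:\vartheta_j\le e\}.
\]
The new vertices have the claimed sizes. It remains to verify the hypothesis of that lemma for $j\notin\mathcal A$.

For small $\delta$, each vertex of order $3\le l\le n$ has size
\begin{equation}\label{eq:size}
\prec\e^{\nu_l-20(l-2)^2\beta-9\beta}\le\e^{(l-2)(d/2-20n\beta)}.
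\end{equation}
The vertices $\RR_l$ carry an extra factor $\e^\omega$, and the last bound holds for mass vertices of every order. For $j\ge n$, Lemma~\ref{lem:diag} gives $\tilde\kappa_j\prec\e^{\nu_n-20n^2\beta}\le\e^{e+2\beta}$, so Lemma~\ref{lem:free} applies.

Now let $3\le j\le n$, and suppose that all counterterms added so far have order below $j$. We claim that on $s_0$-regular test functions
\begin{equation}\label{eq:claim}
\tilde\kappa_j=\e^{\nu_j}\tau_j^*+O_\prec(\e^{\vartheta_j+2\beta}).
\end{equation}
By \eqref{eq:size}, a diagram with $\sum(l-2)>j-2$ is $\prec\e^{\nu_j+d/2-20n^2\beta}$, and a diagram containing $\RR_2$ is $\prec\e^{\nu_j+\theta/2-20n^2\beta}$. Both are covered by the error term when $\beta$ is small.

Suppose next that $\sum(l-2)=j-2$ and that the diagram contains some $\RR_l$ with $3\le l<j$. It then has $r\ge2$ vertices of order at least three, and $\sum(l-2)^2\le(j-2)^2-r(r-1)$. Its exponent is therefore at least
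\[
\vartheta_j+\big(20r(r-1)-9r\big)\beta\ge\vartheta_j+2\beta .
\]
In (A) the only remaining diagram is a single mass vertex, of size $\e^{\nu_j}\le\e^{\vartheta_j+2\beta}$. In (B) the remaining diagrams are the trees of $\PP^*$, and Lemma~\ref{lem:tree}(a) removes $k_\lambda$ if $k_0$ is large. This proves \eqref{eq:claim}.

For small $\beta$ the $\vartheta_j$, $3\le j\le n$, are increasing. So \eqref{eq:claim} applies to every $j<n$ outside $\mathcal A$, and for such $j$ we have $\vartheta_j>e$. In (A), Lemma~\ref{lem:free} gives the required bound on $\D\kappa_j$. In (B) it follows from $\mathsf S(n-1)$, provided that $\delta\le c$. This completes the induction. The last assertion is \eqref{eq:claim} with $j=n$.
\end{proof}

\subsection{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
\emph{Step 1: size of the cumulants.} In situation (A), Proposition~\ref{prop:iter} gives $e_n\ge\nu_n-30n^2\beta$ for every small $\beta$. Hence
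\begin{equation}\label{eq:sharp}
e_n=\nu_n\qquad\text{for all }n\ge3,
\end{equation}
uniformly over all coefficients with given $\Lambda$ and $r_0$.

\emph{Step 2: cumulants with the total mass.} Fix $\varphi$ with spatial mean zero. Let $\mathcal C^N_\rho(\varphi)$ be the variance of $u(\varphi)$ when the particle number is Poisson$(\rho N)$, for $\rho\in[1/2,1]$. This system is our model with parameter $\rho N$ and a dilated coefficient, whose range is at most $r_0$ and whose bulk diffusion matrix is $\ab(\rho)$. By Proposition~\ref{prop:particles}, $H(\rho)=\mathcal C^N_\rho(\varphi)-\mathcal C_\rho(\varphi)\prec\e^\theta$, uniformly in $\rho$. By \eqref{eq:tilt} and \eqref{eq:sharp}, applied at each $\rho$, and by the smoothness of $\ab$, all derivatives of $H$ are $\prec1$. The interpolation inequality $\|H\|_{C^j}^2\lesssim\|H\|_{C^0}\|H\|_{C^{2j}}$ shows that they are in fact $\prec\e^{\theta/2}$. With Lemma~\ref{lem:tree}(b) we get
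\begin{equation}\label{eq:ward}
(\kappa_n-\e^{\nu_n}\tau_n)(\varphi,\varphi,\mathbf 1,\dots,\mathbf 1)\prec\e^{\nu_n+\theta/2}.
\end{equation}

\emph{Step 3: $\mathsf S(n-1)$ implies $\mathsf S(n)$.} Take the SPDE of Proposition~\ref{prop:iter} in situation (B). For small $\beta$ it satisfies $\tilde\kappa_n=\e^{\nu_n}\tau_n+O_\prec(\e^{\nu_n+\omega/2})$. Apply Proposition~\ref{prop:vertex} with
\[
m=n,\qquad\eta=\e^{\nu_n-30n^2\beta},\qquad s=\lambda^{1/2},\qquad\sigma=s\e^{-\gamma},\qquad S=\e^{c'}.
\]
If $\beta,\delta$ are small and $L$ is large, then $\err\le\e^{\nu_n+\omega/2}\le\e^{\nu_n}s^{1/2}$ for all small $\gamma,c'$. By \eqref{eq:small}, \eqref{eq:sharp} and Lemma~\ref{lem:tree}(a), we may take $\eta'=(\e/s)^{\nu_n}\e^{-o(1)}$. The monomials of dimension at least $nd/2+3$ therefore contribute $O_\prec(\e^{\nu_n}s^{1/2})$ once $\gamma$ and $c'$ are small.

A conservative term of dimension $nd/2+2$ has exactly two space derivatives. After integration by parts we thus find diagonal matrices $A_N,B_N$ such that
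\begin{equation}\label{eq:marg}
(\kappa_n-\e^{\nu_n}\tau_n)(\varphi,\dots,\varphi)=\iint v^{n-2}\,\nabla f\cdot(A_N\nabla f+B_N\nabla v)+O_\prec(\e^{\nu_n}s^{1/2})
\end{equation}
for all $S$-regular $\varphi$. Adding $y\mathbf 1$ to $\varphi$ replaces $v$ by $v+y$ and leaves $f$ unchanged. Compare the coefficient of $y^{n-2}$ with \eqref{eq:ward}. For each fixed $\varphi$ with spatial mean zero this gives
\[
\iint\nabla f\cdot(A_N\nabla f+B_N\nabla v)\prec\e^{\nu_n}s^{1/2}.
\]
By \eqref{eq:shell}, this quadratic form in $f$ has the symbol
\[
p\cdot A_Np+\frac{2(p\cdot\ab p)^2}{p_0^2+(p\cdot\ab p)^2}\,p\cdot B_Np,\qquad p_0\in\R,\quad p\in2\pi\mathbb Z^d\setminus\{0\}.
\]
The symbol determines $A_N$ and $B_N$, so finitely many fixed $\varphi$ determine them as well. Hence $A_N,B_N\prec\e^{\nu_n}s^{1/2}$, and \eqref{eq:marg} gives $\mathsf S(n)$ with a smaller constant.

By induction $\mathsf S(m)$ holds for all $m$. Since $N^{-m/2}\e^{\nu_m}=N^{1-m}$, this proves (ii).
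\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $n=2K+3$, so that $\nu_n=dK+d/2$. Since $\mathsf S(n-1)$ holds, Proposition~\ref{prop:iter} applies in situation (B). For small $\beta$ and every sufficiently small $\delta$, the fields agree to order $N^{-K}$ at scale $\lambda^{1/2}$. The counterterm $\RR_N=\sum_j\RR_j$ has degree at most $n-2=2K+1$. It is built in a number of steps that does not depend on $N$, each involving a fixed finite set of derivatives. Moreover $|\RR_j|\lesssim\e^{\nu_j+\omega/2}$, so its coefficients are $O(\e^{\omega/2})$.

Proposition~\ref{prop:well} gives well-posedness, mass conservation and positivity. Finally $\sqrt N(\rho^N-1)=k_\lambda*u$, and for fixed $\varphi$ the vanishing moments give $(k_\lambda*u-u)(\varphi)\prec\lambda^{k_0}$. This is $O(N^{-K})$ for large $k_0$, and \eqref{eq:main} follows.
\end{proof}

\end{document}
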